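\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{definition}{Definition}
\newtheorem*{claim}{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fb}{\mathfrak{b}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\genus}{genus}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Nonsingular equations and the Thurston norm]{Nonsingular equations, the Thurston norm and topological ribbon concordance}
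\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Zemke used knot Floer homology to show that the knot genus is monotone under smooth ribbon concordance. We show that this inequality, and its analogue for the Thurston norm, depend only on the fundamental group of the cobordism. In particular they hold for topological concordances and cobordisms which have the homotopy type of ribbon ones. The underlying result is that Gabai's inequality for maps of non--zero degree persists when we adjoin a solution of a nonsingular system of equations to the fundamental group of the target. For homotopy ribbon concordances in the weaker sense of Friedl and Powell we obtain the genus inequality under either of two additional hypotheses.
\end{abstract}
\maketitle

\section{Introduction}

Our results concern the following way of enlarging a group $\pi$. Given words $r_1,\dots,r_q\in \pi*\langle x_1,\dots,x_p\rangle$ we form
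\[ \Gamma=\big(\pi*\langle x_1,\dots,x_p\rangle\big)/\langle\!\langle r_1,\dots,r_q\rangle\!\rangle.\]
We call this a \emph{presentation of $\Gamma$ over $\pi$}. Its \emph{exponent matrix} is the $q\times p$--matrix of exponent sums of the $x_j$ in the $r_i$. If this matrix has rank $q$, then $\pi\to\Gamma$ is a \emph{nonsingular extension}. A pair $(W,N)$ of connected CW--complexes is \emph{nonsingular} if $\pi_1(N)\to\pi_1(W)$ is a nonsingular extension. The basic example is the exterior of a ribbon concordance, relative to the exterior of the smaller knot \cite{Gor81}.

All manifolds in this paper are compact and oriented, and those of dimension three and four are connected. For a surface $S$ we write $\chi_-(S)$ for the sum of $\max\{0,-\chi\}$ over its components. If $M$ is a 3--manifold, then the \emph{Thurston norm} $\|\phi\|_T$ of $\phi\in H^1(M;\Z)$ is the least value of $\chi_-$ on embedded surfaces dual to $\phi$ \cite{Th86}. Our main result is the following.

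\begin{theorem}\label{thm:main}
Let $N$ be an irreducible 3--manifold with empty or toroidal boundary and let $(W,N)$ be a nonsingular pair. Let $M$ be a 3--manifold and let $f:(M,\partial M)\to (W,\partial N)$ be a map with $f_*[M]=d[N]\in H_3(W,\partial N;\Q)$ for some $d\ne 0$. Then for all $\phi\in H^1(W;\Z)$ we have
\[ \|f^*\phi\|_T\geq \|\phi|_N\|_T.\]
\end{theorem}

For $W=N$ this is due to Gabai \cite{Ga83}, who obtains it with an extra factor $|d|$. The case that interests us most is that of a 4--manifold $W$. By a \emph{topological cobordism} between $M$ and $N$ we mean a topological 4--manifold with boundary $M\cup(\partial N\times [0,1])\cup -N$.

\begin{theorem}\label{thm:cob}
Let $N$ be as above and let $W$ be a topological cobordism between $M$ and $N$ with $H_1(W,N;\Q)=0$. Assume that $\pi_1(W)$ has a presentation over $\pi_1(N)$ with no more relators than generators. Then $\|\phi|_M\|_T\geq\|\phi|_N\|_T$ for all $\phi\in H^1(W;\Z)$.
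\end{theorem}

The hypotheses hold if $H_*(W,N;\Q)=0$ and $W$ is homotopy equivalent, relative to $N$, to a complex obtained from $N$ by adding finitely many cells of dimension one and two. For smooth ribbon homology cobordisms the inequality was proved by Daemi, Lidman, Vela-Vick and Wong \cite{DLVW22}. Their theorem extends the genus inequalities of Zemke \cite{Ze19} and Miller--Zemke \cite{MZ21}. All three proofs use Floer homology and a smooth handle decomposition.

Now let $K\subset S^3$ be a knot with exterior $X_K$, meridian $\mu$ and longitude $\lambda$. In this case there is a purely group theoretic statement.

\begin{theorem}\label{thm:knot}
Let $\pi_1(X_K)\to\Gamma$ be a nonsingular extension and let $\phi:\Gamma\to\Z$ be a homomorphism with $\phi(\mu)=1$. If a non--zero power of $\lambda$ is a product of $h$ commutators of elements of $\Ker(\phi)$, then $h\geq\genus(K)$.
\end{theorem}

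A locally flat concordance from $J$ to $K$ with exterior $W$ is called \emph{homotopy ribbon} \cite{FP20} if $\pi_1(X_J)\to\pi_1(W)$ is surjective and $\pi_1(X_K)\to\pi_1(W)$ is injective. Friedl and Powell showed that the Alexander polynomial of $K$ then divides that of $J$, and further obstructions were found in \cite{FKLNP22}. It is natural to ask whether Zemke's inequality holds in this setting. We know of no earlier answer beyond the cases where a polynomial invariant from these papers detects the genus.

\begin{theorem}\label{thm:conc}
Let $W$ be the exterior of a locally flat concordance from $J$ to $K$. Then $\genus(J)\geq\genus(K)$ in each of the following cases.
\begin{enumerate}
\item The group $\pi_1(W)$ has a presentation over $\pi_1(X_K)$ with no more relators than generators.
\item The concordance is homotopy ribbon and $b_1^{(2)}(\pi_1(W))=0$.
\end{enumerate}
\end{theorem}

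Part (1) shows that the genus inequality is not a smooth phenomenon: it holds for every topological concordance with the homotopy type of a ribbon concordance. We stress that we do not answer the question for all homotopy ribbon concordances. The case where both (1) and (2) fail remains open, cf.\ Section \ref{section:questions}.

Our method can be compared with Friedl's approach \cite{Fr07} to the monotonicity theorems of Cochran and Harvey. It rests on two observations. The degree of Reidemeister torsion measures the twisted homology of an infinite cyclic cover, so it is bounded by every dual surface. Moreover ranks can only drop when the coefficients are specialized. To apply this to $W$ one needs coefficients which detect the Thurston norm of $N$ and for which $(W,N)$ is acyclic. For epimorphisms between knot groups the analogous difficulty was overcome by S\'anchez-Peralta \cite{SP26}, building on \cite{FL19}, but there the coefficient group is a 3--manifold group. Here we know almost nothing about $\pi_1(W)$. For recent results on fibered classes we refer to \cite{AR26,Su26}.

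Our argument has analogues of both observations and dispenses with acyclicity. The analogue of the degree is the rank of the cup product on the infinite cyclic cover (cf.\ \cite{Mi68}). This rank does not drop when we pass from $N$ to $M$, provided that cohomology classes extend over $W$. To extend them we realize them as tangent vectors to a family of unitary representations, and we extend the whole family using the theorem of Gerstenhaber and Rothaus. The families we construct satisfy the relations only up to matrices of small rank.

Several of these ingredients are borrowed. The use of \cite{GR62} for ribbon concordances goes back to Gordon, and it was combined with real algebraic geometry in \cite{DLVW22} and by Agol \cite{Ag22}. The form on the tangent space is Goldman's \cite{Gol84}. Approximation in the rank metric appears for example in \cite{AP17}, and the relation between spaces of almost representations and $L^2$--Betti numbers is familiar from free entropy dimension (cf.\ \cite{MS05}).

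Section \ref{section:prelim} collects the topological input. In Section \ref{section:forms} we define the forms and bound their rank from above. In Section \ref{section:families} we construct families on which the rank is large. Theorems \ref{thm:main} and \ref{thm:cob} are proved in Section \ref{section:proof}, and Theorems \ref{thm:knot} and \ref{thm:conc} in Section \ref{section:knots}. Section \ref{section:questions} lists some problems.

\section{Nonsingular pairs and infinite cyclic covers}\label{section:prelim}

\subsection{Models}
Let $(W,N)$ be a nonsingular pair. We attach a loop to $N$ for each $x_j$ and a 2--cell for each $r_i$, and we call the result $Y$ a \emph{model} for $(W,N)$. The inclusion of $N$ extends to a map $Y\to W$ which is an isomorphism on fundamental groups. The boundary map $C_2(Y,N)\to C_1(Y,N)$ is given by the exponent matrix, hence $H_2(Y,N;\Q)=0$. Conversely, suppose that $Y$ is obtained from a connected complex $N$ by attaching finitely many cells of dimension one and two. If $H_2(Y,N;\Q)=0$, then $(Y,N)$ is nonsingular.

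\begin{theorem}[Gerstenhaber--Rothaus \cite{GR62}]\label{thm:gr}
If the exponent matrix of $r_1,\dots,r_q\in U(n)*\langle x_1,\dots,x_p\rangle$ has rank $q$, then the system $r_1=\dots=r_q=1$ has a solution in $U(n)$.
\end{theorem}

The theorem is usually stated for $p=q$. The general case follows by setting $p-q$ suitable variables equal to $1$.

\subsection{Infinite cyclic covers}
Given a space $X$ and $\phi\in H^1(X;\Z)$ we represent $\phi$ by a map $X\to\R/\Z$ and we denote the pullback of $\R\to\R/\Z$ by $X_\phi$. For $A\subset X$ we write $A_\phi$ for the preimage of $A$. If $t$ generates the deck group, then the exact sequence
\[ 0\to C_*(X_\phi,A_\phi)\xrightarrow{t-1}C_*(X_\phi,A_\phi)\to C_*(X,A)\to 0\]
gives a natural homomorphism $\partial_\phi:H_3(X,A)\to H_2(X_\phi,A_\phi)$.

Let $M$ be a 3--manifold and let $S$ be an embedded surface dual to $\phi\in H^1(M;\Z)$. We can arrange that $S$ is the preimage of the regular value $0\in\R/\Z$. We identify $S$ with the level $0$ of the induced map $M_\phi\to\R$. The region between the levels $0$ and $1$ lifts the fundamental class, so $\partial_\phi[M]=[S]$.

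\begin{lemma}\label{lem:special}
If $Y$ is a model and $\phi\in H^1(Y;\Z)$, then $H_2(Y_\phi,N_\phi;\Q)=0$.
\end{lemma}

\begin{proof}
The boundary map is given by a $q\times p$--matrix over $\Q[t^{\pm1}]$. Setting $t=1$ we obtain the exponent matrix, so some $q\times q$--minor is non--zero.
\end{proof}

\subsection{$L^2$--Betti numbers}
We refer to \cite{Lu02} for $L^2$--Betti numbers and to \cite{Ga83} for sutured manifolds. The next theorem expresses that the $L^2$--version of the bounds in \cite{Fr07} is sharp.

\begin{theorem}[Herrmann \cite{Her23}]\label{thm:herrmann}
Let $(P,R_+,R_-,\gamma)$ be a connected taut sutured manifold with infinite fundamental group. Assume that the components of $\gamma$ and $R_\pm$ are $\pi_1$--injective. Then all $L^2$--Betti numbers of $(P,R_-)$ and of $(P,R_+)$ vanish.
\end{theorem}

Let $N$ be a closed irreducible 3--manifold and let $\phi\in H^1(N;\Z)$ be non--zero. Among the norm minimizing surfaces dual to $\phi$ we pick one, $\Sigma$, with the least number of components. No non--empty union of components of $\Sigma$ is null--homologous. It follows that the components are incompressible of positive genus. It also follows that each component $P$ of $N$ cut along $\Sigma$ is a taut sutured manifold with $R_+$ and $R_-$ non--empty. For $m\geq1$ we denote by $N_m\subset N_\phi$ the preimage of $[-m,m]$. Every component of $N_m$ meets the level $\Sigma$.

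\begin{lemma}\label{lem:window}
Let $Z$ be a connected complex obtained from $N_m$ by attaching finitely many 1--cells. Then $H=\pi_1(Z)$ is infinite and residually finite, $Z$ is homotopy equivalent to the 2--complex of a finite presentation of $H$, and
\[ b_2^{(2)}(Z)=b_2^{(2)}(Z,\Sigma)=0.\]
\end{lemma}

\begin{proof}
The components of $N_m$ are 3--manifolds with non--empty boundary, so they have 2--dimensional spines. Their groups are infinite and inject into $\pi_1(N)$, which is residually finite \cite{Hem87}. The group $H$ is the free product of these groups and a free group, so it is residually finite as well.

We can build $N_m$ from $\Sigma$ by attaching copies of the manifolds $P$ along $R_-$ or along $R_+$. Each copy is $\pi_1$--injective in $Z$. By Theorem \ref{thm:herrmann}, induction of coefficients and excision, the $L^2$--Betti numbers of $(N_m,\Sigma)$ with respect to $H$ vanish. Attaching 1--cells does not affect degree two, so $b_2^{(2)}(Z,\Sigma)=0$. Finally the second $L^2$--Betti number of $\Sigma$ with respect to $H$ is zero, since its components have infinite image in $H$.
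\end{proof}

\section{Bilinear forms on families of representations}\label{section:forms}

\subsection{Definition of the forms}
Let $\fu$ be the Lie algebra of $U(n)$ with the inner product $\langle X,X'\rangle=-\mathrm{tr}(XX')$. It has real dimension $n^2$. Let $F$ be a free group of rank $k$ and let $\rho\in\Hom(F,U(n))=U(n)^k$. For $f\in F$ we write $A_f=\Ad\rho(f)$. A tangent vector $\dot\rho$ at $\rho$ is the same as a cocycle $u:F\to\fu$, via $u(f)=\dot\rho(f)\rho(f)^{-1}$. Thus $u(ff')=u(f)+A_fu(f')$. The coboundary of $X\in\fu$ is $\delta X(f)=X-A_fX$.

Let $T$ be a real vector space together with a linear map to the space of cocycles, for example the tangent space of a manifold mapping to $U(n)^k$. Evaluation at $f$ gives a linear map $\theta_f:T\to\fu$. Now consider triples $(A,\theta,\beta)$, where $A$ is an orthogonal transformation of $\fu$, $\theta:T\to\fu$ is linear and $\beta$ is a bilinear form on $T$. They form a group under
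\begin{equation}\label{eq:group}
(A,\theta,\beta)(A',\theta',\beta')=\big(AA',\,\theta+A\theta',\,\beta+\beta'+\langle\theta(\cdot),A\theta'(\cdot)\rangle\big).
\end{equation}
The triples $(1,0,\beta)$ are central. Since $F$ is free we can lift $f\mapsto(A_f,\theta_f)$ to a homomorphism $f\mapsto(A_f,\theta_f,\beta_f)$. Two lifts differ by a homomorphism to the center. Therefore $\beta_w$ does not depend on the lift if $w\in[F,F]$. In particular it is natural under homomorphisms of free groups.

If $\Pi=F/R$, then we identify $H_2(\Pi;\Z)$ with $(R\cap[F,F])/[R,F]$ using Hopf's formula.

\begin{lemma}\label{lem:beta}
Let $w\in[F,F]$.
\begin{enumerate}
\item For every cocycle $u$ and every $X\in\fu$ we have
\[ \beta_w(u,\delta X)=-\langle u(w),A_wX\rangle,\qquad \beta_w(\delta X,u)=\langle X,u(w)\rangle.\]
\item If $\rho$ and the cocycles $u,v$ factor through $\Pi=F/R$ and if $w\in R$, then up to a universal sign $\beta_w(u,v)$ is the value of $[u]\cup[v]\in H^2(\Pi;\R)$ on the class of $w$.
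\end{enumerate}
\end{lemma}

\begin{proof}
The functions $f\mapsto\beta_f(u,\delta X)$ and $f\mapsto-\langle u(f),A_fX\rangle$ both satisfy
\[ b(ff')=b(f)+b(f')+\langle u(f),A_f\,\delta X(f')\rangle.\]
Their difference is a homomorphism to $\R$, so it vanishes on $w$. The second formula is proved in the same way.

For (2) note that $(f,f')\mapsto\langle u(f),A_fv(f')\rangle$ represents the cup product. By (\ref{eq:group}) the function $f\mapsto\beta_f(u,v)$ describes a lift of $F\to\Pi$ to the corresponding central extension. The restriction of such a lift to $R\cap[F,F]$ is the evaluation of the extension class.
\end{proof}

\subsection{Negligible errors}
We now consider a sequence of data $(n_i,\rho_i,T_i)$ as above, for a fixed group $F$ and with $n_i\to\infty$. We mostly suppress the index $i$.

\begin{definition}
A sequence of linear maps or of bilinear forms is \emph{negligible} if its rank is $o(n^2)$. We denote by $\mathcal{B}$ the real vector space of sequences of bilinear forms on the $T_i$, modulo the negligible ones.
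\end{definition}

\begin{lemma}\label{lem:hopf}
Let $\Pi=F/R$. Assume that $A_r-1$ and $\theta_r$ are negligible for all $r$ in a set of normal generators of $R$. Then they are negligible for all $r\in R$, and $w\mapsto\beta_w$ induces a $\Q$--linear map $H_2(\Pi;\Q)\to\mathcal{B}$.
\end{lemma}

\begin{proof}
We call two sequences of triples equivalent if they differ in each coordinate by a negligible sequence. Rank is subadditive and does not increase under composition. Hence (\ref{eq:group}) respects this relation, and the equivalence classes form a group. It contains $\mathcal{B}$ as the central subgroup of classes $(1,0,\beta)$. The normal generators of $R$ map into $\mathcal{B}$, so all of $R$ maps into $\mathcal{B}$ and $[R,F]$ maps trivially. The lemma now follows from Hopf's formula.
\end{proof}

\subsection{The upper bound given by a surface}
The following proposition plays the role of the bound on the degree of the torsion. Note that it does not assume that the surface relation holds.

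\begin{proposition}\label{prop:upper}
Let $F=\langle a_1,b_1,\dots,a_g,b_g\rangle$ with $g\geq1$ and let $w=\prod_j[a_j,b_j]$. Let $\M\to\Hom(F,U(n))$ be a smooth map from a (not necessarily compact) manifold. Then at all points of an open dense subset of $\M$ the form $\beta_w$ on the tangent space $T$ satisfies
\[ \rank\beta_w\leq(2g-2)n^2+2n+\rank(A_w-1)+2\rank\theta_w.\]
\end{proposition}

\begin{proof}
Let $\fc\subset\fu$ be the subalgebra of vectors fixed by all $A_f$. It is the kernel of a smooth family of linear maps, so its dimension is locally constant on an open dense subset of $\M$. We work at a point of this subset. Let $\fl$ be the centralizer of $\fc$ in $\fu$. Both $\fl$ and $\fl^\perp$ are invariant under the $A_f$ and under $\ad(\fc)$. We decompose cocycles accordingly as $u=u'+u''$.

\begin{claim}
If $u$ comes from $T$, then $u''$ is a coboundary.
\end{claim}

Let $\rho_s$ be a path in the family with derivative $u$, and let $c\in\fc$. Since $\dim\fc$ is locally constant, $c$ extends to a smooth path $c_s$ with $\Ad\rho_s(f)c_s=c_s$ for all $f$. Differentiating gives $[u(f),c]=\delta\dot c(f)$. Hence $\ad(c)u''$ is a coboundary with values in $\fl^\perp$. Let $c_1,c_2,\dots$ be a basis of $\fc$. The operator $\Delta=\sum_j\ad(c_j)^2$ commutes with the $A_f$ and is negative definite on $\fl^\perp$. Since $\Delta u''$ is a coboundary, so is $u''$. This proves the claim.

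Passing from $T$ to $\Ker(\theta_w)$ lowers the rank of $\beta_w$ by at most $2\rank\theta_w$. For $u,v\in\Ker(\theta_w)$ the cocycles $u',u'',v',v''$ all vanish on $w$. By the claim and Lemma \ref{lem:beta} (1) we get $\beta_w(u,v)=\beta_w(u',v')$. It therefore suffices to bound the rank of $\beta_w$ on
\[ V=\{z:F\to\fl\mbox{ cocycle}\,|\,z(w)=0\}.\]

Write $\ell=\dim\fl$ and $e=\dim(\fl\cap\fc)$. The algebra $\fl\cap\fc$ is abelian, so $e\leq n$. For any cocycle $z$ we have
\[ z([a,b])=(1-A_{aba^{-1}})z(a)+(A_a-A_{[a,b]})z(b).\]
A vector of $\fl$ which is orthogonal to all these values is fixed by $aba^{-1}$ and by $[a,b]a^{-1}$, hence by $a$ and $b$. Applying this successively to $[a_1,b_1],\dots,[a_g,b_g]$ we see that a vector of $\fl$ which is orthogonal to all $z(w)$ lies in $\fc$. Thus $\dim V\leq(2g-1)\ell+e$.

If $X\in\fl$ satisfies $A_wX=X$, then $\delta X$ lies in $V$, and by Lemma \ref{lem:beta} (1) it lies in the radical of $\beta_w|_V$. These coboundaries form a space of dimension at least $\ell-\rank(A_w-1)-e$. The rank of $\beta_w|_V$ is therefore at most $(2g-2)\ell+2e+\rank(A_w-1)$. Since $\ell\leq n^2$ the proposition follows.
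\end{proof}

\section{Families of almost representations}\label{section:families}

Let $Z$, $\Sigma$ and $H$ be as in Lemma \ref{lem:window}. We pick a presentation
\[ H=\langle y_1,\dots,y_k\,|\,s_1,\dots,s_l\rangle\]
whose 2--complex is homotopy equivalent to $Z$. For each component $\Sigma_c$ of $\Sigma$ we pick a base path and we lift standard generators of $\pi_1(\Sigma_c)$ to words in the $y_j$. The product of commutators $w_c$ of these words represents $[\Sigma_c]\in H_2(H;\Z)$.

\begin{proposition}\label{prop:lower}
There exist sequences $n_i\to\infty$ and $\epsilon_i\to0$, and non--empty semi--algebraic smooth submanifolds $\M_i\subset U(n_i)^k$, such that the following hold on the tangent space at every point of $\M_i$.
\begin{enumerate}
\item The maps $A_{s_j}-1$ and $\theta_{s_j}$ have rank at most $\epsilon_in_i^2$ for $j=1,\dots,l$.
\item The form $\sum_c\beta_{w_c}$ has rank at least $(\chi_-(\Sigma)-\epsilon_i)n_i^2$.
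\end{enumerate}
\end{proposition}

\begin{proof}
Let $Q$ run through the quotients of $H$ by a descending chain of finite index normal subgroups with trivial intersection. Write $n=|Q|$ and let $\rho_0:H\to U(n)$ be the left regular representation on $\C[Q]$. L\"uck's approximation theorem \cite{Lu94} says that the Betti numbers of the $Q$--covers of a finite CW--pair, divided by $n$, converge to the $L^2$--Betti numbers. By Lemma \ref{lem:window} we get
\begin{equation}\label{eq:small}
\dim H^2(Z;\C[Q])=o(n),\qquad \dim H^2(Z,\Sigma;\C[Q])=o(n).
\end{equation}
The complexification of $\fu$ is the space of all matrices, with basis $E_{a,a'}$ for $a,a'\in Q$. For each $q\in Q$ the matrices $E_{a,aq}$, $a\in Q$, span a copy of the regular representation, with $E_{a,aq}$ corresponding to $a$. Thus $\fu\otimes\C\cong\C[Q]^n$.

We first construct $\M$. The coboundary map $\C[Q]^k\to\C[Q]^l$ of the presentation has cokernel $H^2(Z;\C[Q])$. By (\ref{eq:small}) this cokernel is spanned by $o(n)$ of the standard basis vectors of $\C[Q]^l$. Let $B\subset\C[Q]$ be the span of the elements of $Q$ which occur in these vectors, so $b=\dim B=o(n)$. Let $\mathrm{pr}$ be the orthogonal projection onto $B^\perp$ and put
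\[ \fb=\{X\in\fu\,|\,\mathrm{pr}\circ X\circ\mathrm{pr}=0\}.\]
This space has dimension at most $2nb$, and its elements are matrices of rank at most $2b$. Its complexification contains $E_{a,aq}$ for all $a\in Q\cap B$ and all $q\in Q$. Consequently the coboundary map
\[ D:\fu^k\to\fu^l,\qquad u\mapsto(u(s_1),\dots,u(s_l))\]
satisfies $D(\fu^k)+\fb^l=\fu^l$.

Near $\rho_0\in U(n)^k$ we consider the map
\[ \Psi(\rho)=\big((\rho(s_j)-1)(\rho(s_j)+1)^{-1}\big)_{j=1,\dots,l}\in\fu^l.\]
Its derivative at $\rho_0$ is $\frac12D$, so it is transverse to $\fb^l$ there. Let $\M$ be the intersection of $\Psi^{-1}(\fb^l)$ with a small open ball around $\rho_0$. This is a semi--algebraic smooth submanifold. Its tangent space at $\rho_0$ contains $\Ker(D)$, the space of cocycles on $H$.

On $\M$ the map $\rho\mapsto\rho(s_j)$ takes values in a submanifold of dimension $\dim\fb$, so $\rank\theta_{s_j}\leq2nb$. Furthermore the matrix $\rho(s_j)-1$ has rank at most $2b$, so $\rank(A_{s_j}-1)\leq4nb$. This proves (1).

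We now evaluate $\sum_c\beta_{w_c}$ at $\rho_0$. By Lemma \ref{lem:beta} (2) its restriction to $\Ker(D)$ is, up to sign, the pullback of the cup product form on $H^1(\Sigma;\fu)$. That form is non--degenerate by Poincar\'e duality, and $\dim H^1(\Sigma;\fu)\geq\chi_-(\Sigma)n^2$. The image of $H^1(Z;\fu)$ in $H^1(\Sigma;\fu)$ has codimension at most $\dim H^2(Z,\Sigma;\fu)$, which is $o(n^2)$ by (\ref{eq:small}). So the rank at $\rho_0$ is at least $\chi_-(\Sigma)n^2-o(n^2)$. The form varies continuously over $\M$ and rank is lower semicontinuous. After shrinking the ball, (2) holds on all of $\M$.
\end{proof}

\section{The Thurston norm of nonsingular pairs}\label{section:proof}

We deduce our results from the following statement about singular surfaces.

\begin{theorem}\label{thm:surface}
Let $N$ be an irreducible 3--manifold with empty or toroidal boundary, let $(W,N)$ be nonsingular and let $\phi\in H^1(W;\Z)$ be primitive. Suppose that a map of a surface $(S,\partial S)\to(W_\phi,\partial N_\phi)$ represents $d\,\partial_\phi[N]\in H_2(W_\phi,\partial N_\phi;\Q)$ for some $d\ne0$. Then $\chi_-(S)\geq\|\phi|_N\|_T$.
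\end{theorem}

\subsection{Proof of Theorem \ref{thm:surface} for closed 3--manifolds}
We can assume that $\phi|_N\ne0$. Let $\Sigma$ and $N_m$ be as in Section \ref{section:prelim}, so that $\partial_\phi[N]=[\Sigma]$ and $\chi_-(\Sigma)=\|\phi|_N\|_T$. Let $Y$ be a model for $(W,N)$. Since $\phi$ is primitive, $Y_\phi$ and $W_\phi$ are connected. They have the same fundamental group $\Lambda=\Ker(\phi)$.

Consider the connected subcomplexes $Y'\subset Y_\phi$ which consist of some $N_m$ and finitely many cells of $(Y_\phi,N_\phi)$. They exhaust $Y_\phi$, because each component of $N_m$ meets $\Sigma$. Hence $\Lambda$ is the direct limit of the groups $\pi_1(Y')$. Surface groups are finitely presented and group homology commutes with direct limits. We can therefore choose $Y'$ so large that, with $\Pi=\pi_1(Y')$, the homomorphisms $\pi_1(S_c)\to\Lambda$ given by the components $S_c$ of $S$ factor through $\Pi$ and
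\begin{equation}\label{eq:class}
\sum_c[S_c]=d\sum_c[\Sigma_c]\in H_2(\Pi;\Q).
\end{equation}
Spheres contribute neither to this sum nor to $\chi_-(S)$, so we discard them.

Let $Z$ be the union of $N_m$ and a minimal set of 1--cells of $(Y',N_m)$ such that $Z$ is connected.

\begin{claim}
The pair $(Y',Z)$ is nonsingular.
\end{claim}

We use rational coefficients. The chain complex of $(Y',N_m)$ is a subcomplex of that of $(Y_\phi,N_\phi)$, and there are no 3--cells. So $H_2(Y',N_m)=0$ by Lemma \ref{lem:special}. By minimality $H_1(Z,N_m)\to H_0(N_m)$ is injective, hence so is $H_1(Z,N_m)\to H_1(Y',N_m)$. The exact sequence of the triple now gives $H_2(Y',Z)=0$, which proves the claim.

With the notation of Section \ref{section:families} we can thus write $\Pi=F/R$. Here $F$ is free on $y_1,\dots,y_k,x_1,\dots,x_p$, and $R$ is normally generated by $s_1,\dots,s_l$ and words $r_1,\dots,r_q$ whose exponent matrix in the $x_j$ has rank $q$. For each $S_c$ we lift the images of standard generators of $\pi_1(S_c)$ to $F$. We denote the resulting product of $\genus(S_c)$ commutators by $v_c\in R\cap[F,F]$.

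Let $\M=\M_i\subset U(n)^k$ be as in Proposition \ref{prop:lower}. The set
\[ \{(y,x)\in\M\times U(n)^p\,|\,r_1(y,x)=\dots=r_q(y,x)=1\}\]
is semi--algebraic, and by Theorem \ref{thm:gr} it projects onto $\M$. A surjective semi--algebraic map has a semi--algebraic section, and a semi--algebraic map on a manifold is smooth on an open dense subset (cf.\ \cite{BCR98}). We thus get a non--empty open subset $\M'\subset\M$ and a smooth map $\M'\to\Hom(F,U(n))$. It extends the given values on the $y_j$, and it sends all $r_j$ to $1$.

For each $c$ we apply Proposition \ref{prop:upper} to the restriction of this family to the lifted generators of $\pi_1(S_c)$. We pick a point of $\M'$ at which all the resulting inequalities hold. Doing this for every $i$ gives a sequence $(n_i,\rho_i,T_i)$, where $T_i$ is the tangent space of $\M_i$ at the chosen point.

We have $A_{r_j}=1$ and $\theta_{r_j}=0$, and $A_{s_j}-1$ and $\theta_{s_j}$ are negligible by Proposition \ref{prop:lower} (1). Hence Lemma \ref{lem:hopf} applies. It shows first that $A_{v_c}-1$ and $\theta_{v_c}$ are negligible, so that
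\[ \rank\sum_c\beta_{v_c}\leq\sum_c(2\genus(S_c)-2)n^2+o(n^2)=\chi_-(S)n^2+o(n^2).\]
Together with (\ref{eq:class}) it also shows that $\sum_c\beta_{v_c}-d\sum_c\beta_{w_c}$ is negligible. The words $w_c$ involve only the $y_j$, so Proposition \ref{prop:lower} (2) gives
\[ \rank\sum_c\beta_{v_c}\geq\chi_-(\Sigma)n^2-o(n^2).\]
Dividing by $n^2$ and passing to the limit we obtain $\chi_-(S)\geq\chi_-(\Sigma)$.\qed

\subsection{Proof of Theorem \ref{thm:surface} for 3--manifolds with boundary}
We can assume that $\|\phi|_N\|_T>0$. Then $N$ is not a solid torus, so $\partial N$ is incompressible and the double $DN$ is irreducible. Let $DW=W\cup_{\partial N}W$, and let $D\phi$ be the pullback of $\phi$ under the folding map. This class is primitive. The Thurston norm is additive under cutting along incompressible tori \cite[Proposition~3.5]{EN85}, hence $\|D\phi|_{DN}\|_T=2\|\phi|_N\|_T$.

Let $Y$ be a model for $(W,N)$. By van Kampen's theorem $DY\to DW$ is an isomorphism on fundamental groups, and by excision $H_2(DY,DN;\Q)=0$. So $(DW,DN)$ is nonsingular. Doubling relative cycles defines a homomorphism
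\[ H_2(W_\phi,\partial N_\phi;\Q)\to H_2((DW)_{D\phi};\Q)\]
which sends $[S]$ to $[DS]$ and $\partial_\phi[N]$ to $\partial_{D\phi}[DN]$. The closed case now gives $2\chi_-(S)=\chi_-(DS)\geq2\|\phi|_N\|_T$.\qed

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:cob}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since the Thurston norm is homogeneous we can assume that $\phi$ is primitive. Let $S\subset M$ be a norm minimizing surface dual to $f^*\phi$. We view it as a level in $M_{f^*\phi}$ and map it to $W_\phi$ by a lift of $f$. By naturality it represents $\partial_\phi f_*[M]=d\,\partial_\phi[N]$. Now apply Theorem \ref{thm:surface}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cob}]
Suppose that the presentation has $p$ generators and $q\leq p$ relators. The cokernel of the exponent matrix over $\Q$ is $H_1(W,N;\Q)=0$. So the matrix has rank $p=q$, and $(W,N)$ is nonsingular. (Here we replace $W$ by a CW--complex which is homotopy equivalent to it relative to $N$.) Sliding $\partial M$ along $\partial N\times[0,1]$ turns the inclusion of $M$ into a map $f:(M,\partial M)\to(W,\partial N)$ with $f_*[M]=[N]$. The result follows from Theorem \ref{thm:main}.
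\end{proof}

\section{Knots and concordances}\label{section:knots}

\subsection{Proof of Theorem \ref{thm:knot}}
We can assume that $K$ is non--trivial. Write $X=X_K$ and let $Y\supset X$ be a model with $\pi_1(Y)=\Gamma$. We have $H_2(X_\phi;\Q)=0$ (cf.\ \cite{Mi68}), so $H_2(Y_\phi;\Q)=0$ by Lemma \ref{lem:special}. Therefore
\[ H_2(Y_\phi,\partial X_\phi;\Q)\to H_1(\partial X_\phi;\Q)=\Q\cdot\lambda\]
is injective. It sends $\partial_\phi[X]$ to $\pm\lambda$. An expression of $\lambda^d$ as a product of $h$ commutators in $\Ker(\phi)=\pi_1(Y_\phi)$ gives a map to $Y_\phi$ of a surface of genus $h$ with one boundary component. By injectivity it represents $\pm d\,\partial_\phi[X]$. Theorem \ref{thm:surface} gives $\max\{0,2h-1\}\geq2\genus(K)-1$.\qed

\subsection{Proof of Theorem \ref{thm:conc} (1)}
We have $H_*(W,X_K;\Z)=0$. As in the proof of Theorem \ref{thm:cob} the pair $(W,X_K)$ is therefore nonsingular, and we conclude by applying that theorem to a generator of $H^1(W;\Z)$. If $K$ is non--trivial this gives $\max\{0,2\genus(J)-1\}\geq2\genus(K)-1>0$.\qed

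\begin{remark}
The hypothesis in (1) is preserved under composition of concordances. Besides ribbon concordances it covers those obtained from slice disks with group $\Z$ \cite{FQ90}. In general the exteriors of these have no smooth structure.
\end{remark}

\subsection{Proof of Theorem \ref{thm:conc} (2)}
In this case acyclic coefficients are available, and we can stay closer to the arguments of \cite{Fr07}. For a group $G$ let $\U(G)$ be the algebra of affiliated operators. We use the following facts (cf.\ \cite{Be82}, \cite[Chapter~8]{Lu02} and \cite{Li06}).
\begin{itemize}
\item The ring $\U(G)$ is von Neumann regular and self--injective. So the homology of a finite complex over $\U(G)$ is finitely generated projective, and cohomology is always the dual of homology.
\item The von Neumann dimension is additive, and a finitely generated projective module of dimension zero is zero.
\item For $\Lambda\subset G$ the map $\U(\Lambda)\otimes_{\Z[\Lambda]}\Z[G]\to\U(G)$ is injective.
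\end{itemize}

We can assume that $K$ is non--trivial. Write $X=X_K$ and $\Gamma=\pi_1(W)$. Let $\phi$ generate $H^1(W;\Z)$, and put $\Lambda=\Ker(\phi)$ and $\U=\U(\Lambda)$. Let $S_J$ and $S_K$ be Seifert surfaces of minimal genus, lifted to $W_\phi$.

\begin{claim}
The restriction $H^1(W_\phi;\U)\to H^1(S_K;\U)$ is surjective.
\end{claim}

Since $\pi_1(X_J)\to\Gamma$ is onto, Poincar\'e duality gives
\[ H_i(W,X;L)\cong H^{4-i}(W,X_J;L)=0\]
for $i\geq3$ and every $\Z[\Gamma]$--module $L$. The group $\pi_1(X)$ has infinite image in $\Gamma$ and $b_1^{(2)}(\Gamma)=0$, so $H_i(W,X;\U(\Gamma))=0$ for $i\leq1$. As $\chi(W,X)=0$ it follows that $H_2(W,X;\U(\Gamma))=0$. Now let $L=\U\otimes_{\Z[\Lambda]}\Z[\Gamma]\subset\U(\Gamma)$. Since $H_3(W,X;\U(\Gamma)/L)=0$ we obtain
\[ H_2(W_\phi,X_\phi;\U)=H_2(W,X;L)=0.\]
Because $\pi_1(X)$ injects into $\Gamma$, Theorem \ref{thm:herrmann} and excision give $H_*(X_\phi,S_K;\U)=0$. Hence $H_2(W_\phi,S_K;\U)=0$, and $H_1(S_K;\U)\to H_1(W_\phi;\U)$ is injective. Dualizing proves the claim.

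Let $V=\partial X\times[0,1]\subset\partial W$. The space $V_\phi$ is homotopy equivalent to the longitude, which has infinite order in $\Lambda$. So $V_\phi$, $\partial S_J$ and $\partial S_K$ are $\U$--acyclic, and we can identify absolute and relative cohomology. In particular $H^1(S_J;\U)$ has dimension $2\genus(J)-1$, and likewise for $K$.

The pairing $(a,b)\mapsto a^*b$ on $\U$ is invariant under left multiplication by $\Lambda$. It defines a cup product $H^1(W_\phi,V_\phi;\U)\times H^1(W_\phi,V_\phi;\U)\to H^2(W_\phi,V_\phi;\U)$, where the last coefficients are untwisted. We have $[X_J]=[X]\in H_3(W,V)$, hence $[S_J]=[S_K]\in H_2(W_\phi,V_\phi)$.

Suppose that $u\in H^1(W_\phi;\U)$ restricts to zero on $S_J$. Then $u\cup v$ vanishes on $[S_K]$ for all $v$. By the claim and Poincar\'e duality on $S_K$ it follows that $u$ restricts to zero on $S_K$. Thus $H^1(S_K;\U)$ is a quotient of a submodule of $H^1(S_J;\U)$. Comparing dimensions concludes the proof.\qed

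\section{Open questions and problems}\label{section:questions}

\begin{enumerate}
\item Does $\genus(J)\geq\genus(K)$ hold for every homotopy ribbon concordance? By duality $H^i(W,X_K;L)=0$ for $i\geq3$ and all $L$, so $(W,X_K)$ satisfies a relative version of Wall's condition $D2$. By Theorem \ref{thm:conc} a counterexample would be such a pair which is $\pi_1$--injective, is not homotopy equivalent to a finite relative 2--complex, and has $b_1^{(2)}(\pi_1(W))>0$.

\item Does Theorem \ref{thm:main} hold with the factor $|d|$? The rank of a form does not see scalar multiples, so a different argument would be needed. Similarly one can ask whether Theorem \ref{thm:knot} holds for commutators of arbitrary elements of $\Gamma$.

\item Let $(W,N)$ be a ribbon homology cobordism. Is there a finite--dimensional representation of $\pi_1(W)$ for which $(W,N)$ is acyclic over $\C(t)$ and whose torsion detects the Thurston norm of $N$? Such a representation would give a finite certificate for Theorem \ref{thm:cob}.
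\end{enumerate}

\end{document}
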